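\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\rth}{\mathbb{R}^3}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{Parabolicity and vertical tangent planes of stable minimal surfaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every complete, orientable, stable minimal surface with boundary in $\rth$ is $\delta$-parabolic for all $\delta>0$. A refinement of the argument locates the vertical tangent planes of such a surface when it has finite topology and is bounded by a vertical line: unless the surface is flat, they occur only along that line. We then classify the embedded surfaces in this class, without assuming properness, area minimization or any bound on area growth. Each is a half-plane, half of Enneper's surface, or half of a Thomsen surface. We also construct a family of properly embedded minimal half-planes bounded by a line which shows that stability is needed.
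\end{abstract}

\section{Introduction.}

This paper concerns two problems on stable minimal surfaces with boundary from the lists of Meeks~\cite{me} and of Meeks and P\'erez~\cite{mp}. The first asks for their conformal type, and we solve it completely. The second asks which embedded ones are bounded by a straight line, and we solve it for finite topology.

By a \emph{stable surface} we mean a connected, oriented minimal surface $M$ immersed in $\rth$, with non-empty smooth boundary, that is complete as a metric space and satisfies
\begin{equation}\label{stab}
Q(f):=\int_M|\nabla f|^2-|A|^2f^2\geq0\qquad\text{for all }f\in C_c^\infty(\Int M).
\end{equation}
We write $t$ for the intrinsic distance to $\partial M$. The surface is \emph{embedded} if the immersion is injective. It has \emph{finite topology} if it is homeomorphic to a compact surface with finitely many interior or boundary points removed. It is \emph{bounded by $\ell$} if the immersion maps $\partial M$ diffeomorphically onto the $x_3$-axis $\ell$.

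Following Meeks and Rosenberg~\cite{mr}, $M$ is \emph{$\delta$-parabolic} if bounded harmonic functions on $\{t\geq\delta\}$ are determined by their values on $\{t=\delta\}$. Their work covers flat surfaces, and the conjecture is that stability suffices. Our first theorem confirms this, with no assumption on the topology or on the boundary.

\begin{theorem}[Parabolicity]\label{th1}
Every stable surface is $\delta$-parabolic for every $\delta>0$.
\end{theorem}

One cannot take $\delta=0$. Let $\D\to\C\subset\rth$ be the branched covering with simple branching at every point over a lattice. Remove small disjoint disks about the branch points, so small that their harmonic measures at a fixed point add up to less than $1$. What remains is a flat stable surface carrying a non-zero bounded harmonic function that vanishes on its boundary.

A minimal surface without vertical tangent planes is stable. The method behind Theorem~\ref{th1} yields a converse.

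\begin{theorem}[Vertical tangent planes]\label{th2}
Let $M$ be a non-flat stable surface of finite topology bounded by $\ell$. Then no interior point of $M$ has a vertical tangent plane.
\end{theorem}

For $a\in[0,1)$, let $\mathcal T_a$ be the image of $\{y\geq0\}$ under the map
\begin{equation}\label{thomsen}
\begin{aligned}
x_1&=(1+a^2)\sinh y\cos x-2ay,\\
x_2&=(1-a^2)\sinh y\sin x,\\
x_3&=(1+a^2)x-2a\cosh y\sin x.
\end{aligned}
\end{equation}
These are halves of the classical surfaces of Thomsen~\cite{th}; see also~\cite{co}. The surface $\mathcal T_0$ is the half of the helicoid bounded by its axis.

\begin{theorem}[Classification]\label{th3}
Let $M$ be an embedded stable surface of finite topology bounded by $\ell$. Up to a similarity, $M$ is a half-plane, the half of Enneper's surface bounded by one of its lines, or one of the surfaces $\mathcal T_a$.
\end{theorem}

White~\cite{wh} proved that half of Enneper's surface minimizes area. P\'erez~\cite{pe} proved that it and the half-plane are the only properly embedded, oriented, stable examples with quadratic area growth. The conjecture in~\cite{mp} is that dropping properness and the growth condition adds only the half-helicoid. An elementary computation, for which we claim no novelty, shows that all the $\mathcal T_a$ have to be added. The content of Theorem~\ref{th3} is that nothing else does.

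The difficulty is that stability, unlike area minimization, comes with no area comparison, so the usual cutoff functions are not available at the outset. We do not settle the classification for infinite topology. Section~\ref{sec:cons} applies Theorem~\ref{th3} to boundary blow-ups of stable embedded disks and gives the unstable examples.

Our argument has features in common with the proof of the one-sided curvature estimate of Meeks and Tinaglia~\cite{mt}, which extends that of Colding and Minicozzi~\cite{cm}. That proof reduces the estimate to locating the vertical tangent planes. It works at the scale of the largest graphical disk about a point, and uses embeddedness through multi-valued graphs. We use similar ingredients, but no theorem of~\cite{mt}. Comparing the graphical scale with the conformal scale gives the conformal type. This excludes interior vertical tangent planes, and embeddedness then forces the separation between sheets to be constant.

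Three ideas are borrowed. Combining the conformal factor with a positive Jacobi function goes back to Fischer-Colbrie and Schoen~\cite{fs,fc}. The argument for the sign of a bounded Jacobi function is of the kind used by Berestycki, Caffarelli and Nirenberg~\cite{bcn}. The integral estimate for the difference of two minimal graphs follows Collin and Krust~\cite{ck}.

\section{Preliminaries.}

We use the following notation.
\begin{itemize}
\item $K=-\frac12|A|^2$ is the Gaussian curvature, $N$ is the unit normal, and $N_3$ is its third component, which is a Jacobi function.
\item $\pi$ is the orthogonal projection to the $(x_1,x_2)$-plane.
\item $\D$ is the open unit disk. In a conformal coordinate $z=x+iy$ the metric is $ds=\lambda|dz|$.
\item $(g,dh)$ is the Weierstrass data, so that
\begin{equation}\label{weier}
d(x_1+ix_2)=\tfrac12\big(\overline{g^{-1}dh}-g\,dh\big),\quad dx_3=\operatorname{Re}dh,\quad ds=\tfrac12(|g|+|g|^{-1})|dh|.
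\end{equation}
\end{itemize}
If $M$ is bounded by $\ell$, Schwarz reflection extends it to a complete minimal surface $\wh M$ without boundary, its \emph{double}. The reflection sends $g$ to $1/\bar g$. Along $\partial M$, which is a geodesic, $N_3=0$ and $dh$ is real.

We need three classical results.

\begin{theorem}[Fischer-Colbrie and Schoen~\cite{fs}]\label{fcs}
Inequality \eqref{stab} holds if and only if $\Delta u+|A|^2u=0$ has a positive solution on $\Int M$.
\end{theorem}

\begin{theorem}[Schoen~\cite{sc}]\label{schoen}
There is a universal $C_0$ such that $|A|\leq C_0/t$ on every stable surface.
\end{theorem}

\begin{theorem}[Lemma 9.6 and Theorem 9.4 in Osserman~\cite{os}]\label{oss}
\leavevmode
\begin{enumerate}
\item Let $f$ be holomorphic and without zeros on $\{0<|\zeta|<1\}$. If every path tending to $0$ has infinite length in the metric $|f\,d\zeta|$, then $f$ has at most a pole at $0$.
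\item A complete orientable minimal surface in $\rth$ of total curvature $-4\pi$ is a catenoid or Enneper's surface.
\end{enumerate}
\end{theorem}

We also record the properties of the examples.

\begin{lemma}
Each $\mathcal T_a$ is an embedded stable surface bounded by $\ell$. Up to a rotation about $\ell$, its Weierstrass data on $\{y\geq0\}$ is
\begin{equation}\label{data}
g=\frac{e^{iz}-a}{1-ae^{iz}},\qquad dh=(1+a^2-2a\cos z)\,dz.
\end{equation}
\end{lemma}

\begin{proof}
Integrating \eqref{weier} with the data \eqref{data} gives \eqref{thomsen}, rotated by a right angle. The surface is complete because $\lambda\geq\frac12(1-a)^2$. It is stable by Theorem~\ref{fcs}, because $|g|<1$ for $y>0$. The real axis is mapped diffeomorphically onto $\ell$.

For fixed $y>0$, the point $(x_1,x_2)$ runs once per period around an ellipse whose support function is
\[
\sinh y\,\sqrt{(1+a^2)^2\cos^2\alpha+(1-a^2)^2\sin^2\alpha}-2ay\cos\alpha .
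\]
This is strictly increasing in $y$ and vanishes at $y=0$, so the ellipses are disjoint and miss the origin. Two interior points with the same projection therefore differ by $2\pi k$ in $x$, for some integer $k$, and their heights differ by $2\pi k(1+a^2)$.
\end{proof}

\section{The proof of Theorem~\ref{th1}.}

Let $M$ be a stable surface and fix a positive Jacobi function $u$ on $\Int M$. The first lemma expresses the graphical scale in conformal terms.

\begin{lemma}\label{disk}
There is a universal $c_0>0$ such that for each $p\in\Int M$ there is a holomorphic map $\varphi\colon\D\to\Int M$ with $\varphi(0)=p$ and $|d\varphi_0|\geq c_0\,t(p)$.
\end{lemma}

\begin{proof}
Rotate so that $g(p)=0$. By Theorem~\ref{schoen}, there is a universal $c_0<\frac14$ such that $|g|\leq1$ on the intrinsic ball $B$ of radius $2c_0t(p)$ about $p$. The holomorphic form $\omega=\partial x_1-i\,\partial x_2$ satisfies $ds=(1+|g|^2)|\omega|$, so $|\omega|\leq ds\leq2|\omega|$ on $B$. Hence the local inverse of $\int_p\omega$ continues analytically, with values in $B$, to the disk of radius $c_0t(p)$. Rescaling this disk gives $\varphi$.
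\end{proof}

\begin{lemma}\label{psi}
The function $u$ is superharmonic, and so is $\psi=\log\lambda+\frac12\log u$ in any conformal coordinate.
\end{lemma}

\begin{proof}
We have $\Delta u=-|A|^2u\leq0$. Moreover,
\[
\Delta\log\lambda=-K=\tfrac12|A|^2,\qquad \Delta\log u=-|A|^2-|\nabla\log u|^2,
\]
so $\Delta\psi=-\frac12|\nabla\log u|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $f$ be bounded and continuous on $\{t\geq\delta\}$, harmonic on $\{t>\delta\}$ and zero on $\{t=\delta\}$. It is enough to show that $f\leq0$. We lift all functions to the universal cover of $\Int M$, which is conformally $\C$ or $\D$.

If the cover is $\C$, then $\max(f,0)$, extended by zero, is a bounded subharmonic function on $\C$. It is therefore constant, and it vanishes where $t<\delta$.

Suppose that the cover is $\D$. Lifting the map of Lemma~\ref{disk} and applying the Schwarz--Pick lemma gives
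\[
\lambda(z)(1-|z|^2)\geq c_0\,t(z).
\]
Since $u$ is positive and superharmonic, comparison with $\log(1/|z|)$ on $\{\frac12<|z|<1\}$ gives $u\geq c(1-|z|)$ on $\D$ for some $c>0$. Consequently there is a constant $C$ such that
\[
\psi+C\geq\tfrac12\log\frac1{1-|z|}\qquad\text{on }\{t\geq\delta\}.
\]
For $\ve>0$, the function $f-\ve(\psi+C)$ is subharmonic on $\{t>\delta\}$ by Lemma~\ref{psi}. It is non-positive on $\{t=\delta\}$ and tends to $-\infty$ as $|z|\to1$. By the maximum principle it is non-positive. Letting $\ve\to0$ finishes the proof.
\end{proof}

\section{The proof of Theorem~\ref{th2}.}

In this section $M$ is a stable surface of finite topology bounded by $\ell$. Theorem~\ref{th1} says nothing about the thin region next to $\ell$. To control that region we replace $\psi$ by $\psi-\log t$, which is superharmonic up to an error of finite mass.

\begin{proposition}\label{conf}
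The double $\wh M$ is conformally a compact Riemann surface with finitely many points removed.
\end{proposition}

\begin{proof}
Since $\wh M$ has finite topology, it is conformally the interior of a compact Riemann surface $\mathcal R$ with possibly empty border, minus finitely many points. Suppose that the border is not empty.

The reflection extends to $\mathcal R$ and fixes only finitely many points of the border. We can therefore choose a coordinate half-disk
\[
U=\{|z|\leq2,\ y>0\}\subset\Int M
\]
whose diameter lies on the border. Let $V=\{|z|<1,\ y>0\}$.

The hyperbolic metric of $\mathcal R$ is at least $c|dz|/y$ on $V$. Lemma~\ref{disk} and the Schwarz--Pick lemma then give $\lambda\geq c\,t/y$ on $V$, with a new $c>0$. Comparing $u$ with the harmonic measure of a small disk in $U$ gives $u\geq cy$ on $V$. Thus
\begin{equation}\label{blow}
\psi-\log t\geq\tfrac12\log\frac1y-C\qquad\text{on }V.
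\end{equation}

We next use Fermi coordinates. Let $\gamma_s(\tau)$ be the unit speed geodesic that leaves $\partial M$ orthogonally at the point of height $s$. Let $c(s)\in(0,\infty]$ be the last time at which it minimizes distance to $\partial M$. The map $(s,\tau)\mapsto\gamma_s(\tau)$ is injective on $\{0<\tau<c(s)\}$ and covers almost all of $M$. In these coordinates $t=\tau$ and the metric is $d\tau^2+J^2ds^2$, where
\[
J_{\tau\tau}=|K|J,\qquad J(s,0)=1,\qquad J_\tau(s,0)=0.
\]
Hence $J\geq1$, and there are no focal points. Convexity of $J$ gives $J-1\leq\tau J_\tau$, from which
\begin{equation}\label{J}
\partial_\tau\Big(\frac J\tau\Big)\geq-\frac1{\tau^2},\qquad \frac{J(s,\tau)}\tau\leq\frac1\tau+\int_0^\tau|K|J .
\end{equation}

\begin{claim}\label{cut}
The integral $\displaystyle\int_{\{c<\infty\}}\int_0^{c(s)}|K|J\,d\tau\,ds$ is finite.
\end{claim}

\begin{proof}
As there are no focal points, each cut point is the end of at least two, and finitely many, minimizing segments. A surface contains only countably many disjoint tripods. So, after discarding countably many values of $s$, each cut point is the end of exactly two segments. These form a simple arc that meets $\partial M$ orthogonally at two points. Arcs belonging to different cut points are disjoint.

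None of these arcs bounds a disk together with an interval of $\partial M$. Such a disk would be a geodesic triangle with two right angles, which is impossible when $K\leq0$. Because $M$ has finite topology, the arcs fall into finitely many isotopy classes.

Two arcs in the same class cut out of $M$ a geodesic hexagon with four right angles. Its exterior angles add up to at most $4\pi$, so $\int|K|\leq2\pi$ on it by the Gauss--Bonnet formula. If a class contains more than one arc, its arcs lie in an increasing union of such hexagons. Each class therefore contributes at most $2\pi$ to the integral.
\end{proof}

\begin{claim}\label{mass}
There is a finite measure $\nu$ on $V$ with $\Delta\log t\geq-\nu$ in the sense of distributions.
\end{claim}

\begin{proof}
Let $\phi\in C_c^\infty(V)$ be non-negative. Integrating by parts along each $\gamma_s$ and using \eqref{J}, we obtain
\begin{align*}
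\int\langle\nabla\phi,\nabla\log t\rangle\,dA
&=\int_\R\int_0^{c(s)}\phi_\tau\,\frac J\tau\,d\tau\,ds\\
&\leq\int_{\{c<\infty\}}\frac{\phi J}{\tau}\Big|_{\tau=c(s)}ds+\int_\R\int_0^{c(s)}\frac{\phi}{\tau^2}\,d\tau\,ds .
\end{align*}
The last line defines $\int\phi\,d\nu$.

Let $S$ be the set of $s$ for which the minimizing part of $\gamma_s$ meets $V$, and let $\tau_0(s)$ be the infimum of the times at which it does. By the second inequality in \eqref{J},
\[
\nu(V)\leq2\int_S\frac{ds}{\tau_0(s)}+\int_{\{c<\infty\}}\int_0^{c(s)}|K|J\,d\tau\,ds .
\]
The second term is finite by Claim~\ref{cut}.

To bound the first, let $\varrho=1/\lambda$ on $U-V$ and $\varrho=0$ elsewhere. For $s\in S$, the segment $\gamma_s([0,\tau_0(s)])$ starts outside $U$ and crosses the half-annulus $U-V$. Therefore
\[
1\leq\Big(\int_0^{\tau_0}\varrho\,d\tau\Big)^2\leq\tau_0\int_0^{\tau_0}\varrho^2J\,d\tau .
\]
Dividing by $\tau_0$ and integrating over $S$ gives $\int_Sds/\tau_0\leq\int_M\varrho^2\,dA=3\pi/2$.
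\end{proof}

Let $P\geq0$ be the Green potential of $\nu$ in $V$. It is finite almost everywhere, since $\nu$ is finite. By Lemma~\ref{psi} and Claim~\ref{mass}, the function $\psi-\log t+P+C$ is superharmonic on $V$. By \eqref{blow} it is non-negative and tends to $+\infty$ along the diameter. It therefore exceeds every multiple of the harmonic measure of the diameter, so it is identically $+\infty$. This contradiction proves the proposition.
\end{proof}

By Proposition~\ref{conf}, logarithmic cutoffs at the punctures give compactly supported Lipschitz functions $\phi_k\colon M\to[0,1]$ such that
\begin{equation}\label{cutoff}
\phi_k=1\text{ on any given compact set for $k$ large},\qquad\int_M|\nabla\phi_k|^2\to0 .
\end{equation}
These functions do not vanish on $\partial M$.

\begin{proof}[Proof of Theorem~\ref{th2}]
If $N_3\equiv0$, then $M$ is flat. So, after choosing the orientation, $f=\max(N_3,0)$ is not identically zero. It vanishes on $\partial M$, so \eqref{stab} extends to the functions $\phi_kf$. Multiplying the Jacobi equation for $N_3$ by $\phi_k^2f$ and integrating gives
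\[
Q(\phi_kf)=\int_Mf^2|\nabla\phi_k|^2\to0 .
\]
Let $\eta\in C_c^\infty(\Int M)$. For $k$ large, the Cauchy--Schwarz inequality for the non-negative form $Q$ gives
\[
Q(f,\eta)^2=Q(\phi_kf,\eta)^2\leq Q(\phi_kf)\,Q(\eta)\to0 .
\]
Hence $f$ is a non-negative solution of the Jacobi equation on $\Int M$. By the strong maximum principle it is positive, so $N_3>0$ on $\Int M$.
\end{proof}

\section{The proof of Theorem~\ref{th3}.}

If $M$ is flat, it is a half-plane. Assume that it is not. By Theorem~\ref{th2} we may take $N_3>0$ on $\Int M$, so that $\Int M$ is a multi-valued graph. For $p\in\Int M$, define the \emph{separation}
\[
w(p)=\inf\{\sigma>0\mid p+\sigma e_3\in M\},
\]
with $w(p)=\infty$ if this set is empty. Since $M$ is not assumed to be proper, we first check that $w$ is well behaved.

\begin{claim}
The function $w$ is a continuous map from $\Int M$ to $(0,\infty]$. Where it is finite, it is locally the difference of two solutions of the minimal surface equation.
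\end{claim}

\begin{proof}
Suppose that a sequence $q_j$ diverges in $M$ and converges in $\rth$ to a point $q$. Then $t(q_j)\to\infty$. Otherwise, along a subsequence, the nearest boundary points would stay in a bounded part of $\ell$, and $q_j$ would stay in a compact subset of $M$.

By Theorem~\ref{schoen}, a subsequence of larger and larger disks in $M$ about $q_j$ converges smoothly to a plane $\Pi$ through $q$. Since $M$ is embedded, $\Pi$ cannot cross $\ell$, so $\Pi$ is vertical. For the same reason $\Pi$ cannot meet $\Int M$, because $N_3>0$ would make the intersection transverse. Hence the vertical line through $q$ misses $\Int M$.

It follows that any compact segment of a vertical line through a point of $\Int M$ has a neighborhood with relatively compact preimage in $M$. Such a line is different from $\ell$ and transverse to $M$. So near the segment, $M$ consists of finitely many disjoint graphs. This proves the claim.
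\end{proof}

\begin{claim}\label{const}
The function $w$ is constant, possibly equal to $\infty$.
\end{claim}

\begin{proof}
On $\{w<\infty\}$, let $N'(p)=N(p+w(p)e_3)$. We work in the local coordinates given by $\pi$, with gradient $D$ and area element $dx=N_3\,dA$. Write the two sheets as graphs of $v$ and $v'=v+w$, and set
\[
W=\sqrt{1+|Dv|^2}=1/N_3,\qquad X=Dv/W,
\]
with $W'$ and $X'$ defined in the same way. The field $X'-X$ is divergence free, $|X'-X|\leq|N'-N|$, and
\[
Dw\cdot(X'-X)=(W'N'-WN)\cdot(N'-N)=\tfrac12(W+W')|N'-N|^2 .
\]

Fix $L>0$ and a Lipschitz function $\eta\geq0$ with compact support in $\Int M$. Testing $\operatorname{div}(X'-X)=0$ against $\eta^2\max(L-w,0)$ gives
\[
\frac12\int_{\{w<L\}}\eta^2|N'-N|^2\,dA\leq2L\int_{\{w<L\}}\eta\,N_3|D\eta|\,|N'-N|\,dA .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{sep}
\int_{\{w<L\}}\eta^2|N'-N|^2\,dA\leq16L^2\int_MN_3^2|D\eta|^2\,dA .
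\end{equation}

Let $r$ be the Euclidean distance to $\ell$. Take $\eta=\phi_k\chi_\ve$, where $\phi_k$ is as in \eqref{cutoff} and $\chi_\ve=\min(1,\max(r/\ve-1,0))$. On the compact support of $\phi_k$ we have $N_3\leq C_kr$, and the set $\{r\leq2\ve\}$ has area at most $C_k\ve$. So the contribution of $D\chi_\ve$ to the right side of \eqref{sep} tends to zero with $\ve$. Since $N_3|D\phi_k|\leq|\nabla\phi_k|$, the contribution of $D\phi_k$ tends to zero as $k\to\infty$.

Thus $N'=N$, and so $Dw=0$, wherever $w$ is finite. The claim follows because $w$ is continuous and $\Int M$ is connected.
\end{proof}

Write the inward conormal at the boundary point of height $s$ as $(\cos\theta(s),\sin\theta(s),0)$. By the Hopf boundary lemma, $N_3$ has non-zero conormal derivative. The Gauss map is conformal, so $\theta'\neq0$. Therefore the polar coordinates $(r,\vartheta)$ of $\pi$ are local coordinates on $M$ up to the boundary, with $\vartheta=\theta(s)$ at $r=0$. This has the following consequence.
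\begin{itemize}
\item[($*$)] If $s_1\neq s_2$ and $\theta(s_1)-\theta(s_2)\in2\pi\mathbb Z$, then there are pairs of interior points with equal projections whose heights tend to $s_1$ and $s_2$.
\end{itemize}
We now reverse the orientation, so that $|g|<1$ on $\Int M$. On $\wh M$ we then have $|g|=1$ exactly along $\partial M$. Claim~\ref{const} leaves two cases.

\medskip
\noindent{\bf Case A:} $w\equiv\infty$.

Here $\pi$ is injective on $\Int M$. By ($*$), $g$ takes each value of modulus one at most once on $\wh M$. By Proposition~\ref{conf} and Picard's theorem, $g$ extends meromorphically across the punctures, and the extension has degree one. So $\wh M$ has total curvature $-4\pi$. The catenoid contains no line, so $\wh M$ is Enneper's surface by Theorem~\ref{oss}, and $M$ is the half of it bounded by $\ell$.

\medskip
\noindent{\bf Case B:} $w$ is a finite constant.

The translation $T$ by $we_3$ maps $M$ into itself and preserves $\partial M$. By completeness it is an isometry of $M$ onto itself. Two interior points with the same projection differ by a power of $T$.

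The map $T$ extends to a conformal automorphism of infinite order of the compactification of $\wh M$. It fixes the puncture that closes $\partial M$ up to a circle, so the compactification is a sphere. Choose a coordinate $z$ with this puncture at $\infty$, such that $M$ is the closed upper half-plane minus a finite set. The map $T$ is real affine and has no real fixed point, so we may assume that it is $z\mapsto z\pm2\pi$. The finite set is invariant under $T$, and hence empty.

Thus $g$ is a bounded holomorphic function of $\zeta=e^{iz}$ on the punctured disk. By ($*$) it is injective on $\{|\zeta|=1\}$, where it has modulus one. So $g$ is an automorphism of $\D$. After a real translation of $z$ and a rotation about $\ell$, we have $g=(\zeta-a)/(1-a\zeta)$ with $a\in[0,1)$.

The zeros of $dh$ are the zeros and poles of $g$, with the same orders. Hence
\[
dh=f(\zeta)\,(1+a^2-2a\cos z)\,dz,
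\]
where $f$ is holomorphic and without zeros on $\C-\{0\}$, and real on the unit circle. For $|\zeta|\leq1$, formula \eqref{weier} gives
\[
ds=\tfrac12|f|\big(|\zeta-a|^2+|1-a\zeta|^2\big)\frac{|d\zeta|}{|\zeta|^2}\leq4\,|f\zeta^{-2}d\zeta| .
\]
The quotient $M/T$ is complete, so $f$ has at most a pole at $0$ by Theorem~\ref{oss}. By reflection the same holds at $\infty$. Therefore $f=c\zeta^k$, and $k=0$ because $f$ is real on the circle. This is the data \eqref{data} up to a real factor, so $M$ is similar to $\mathcal T_a$. The proof of Theorem~\ref{th3} is complete. \qed

\section{Consequences and examples.}\label{sec:cons}

Theorem~\ref{th3} describes how the curvature of stable embedded disks can blow up along a straight piece of boundary. No bound on area is needed.

\begin{corollary}
Let $\Sigma_n$ be compact, embedded, stable minimal disks. Let $I_n\subset\partial\Sigma_n$ be a straight segment, and let $d_n$ be the intrinsic distance to $\partial\Sigma_n-I_n$. Suppose that $\sup d_n|A_{\Sigma_n}|\to\infty$. Then, after passing to a subsequence and applying similarities, the $\Sigma_n$ converge smoothly as pointed surfaces to half of Enneper's surface or to some $\mathcal T_a$.
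\end{corollary}

\begin{proof}
Let $q_n$ maximize $d_n|A|$, and rescale so that $|A|(q_n)=1$. Then $|A|\leq2$ on intrinsic balls about $q_n$ whose radii tend to infinity. By Theorem~\ref{schoen}, $q_n$ stays at bounded distance from $I_n$.

Reflection in $I_n$ produces simply-connected surfaces with $K\leq0$, whose injectivity radii at $q_n$ tend to infinity. So, after rigid motions, a subsequence converges to a non-flat, simply-connected stable surface $M$ bounded by $\ell$. It remains to check that $M$ is embedded.

By Theorem~\ref{th2}, an interior point of $M$ lying on $\ell$ would be a transverse intersection. This is impossible in a limit of embedded surfaces. Suppose that two interior points $p$ and $p'$ have the same image. By the maximum principle they have neighborhoods with the same image. Continue this identification along a path from $p$ to $\partial M$. When one of the two points reaches $\partial M$, the other lies on $\ell$, so it is the same boundary point. The two paths then coincide, and $p=p'$. Theorem~\ref{th3} now applies.
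\end{proof}

Without stability there is another evident example, the half of the helicoid bounded by a ruling. There are also less evident ones, which we have not found in the literature.

\begin{proposition}
For $b\in\R$, the data
\[
g=z\,e^{bz^2},\qquad dh=-iz\,dz\qquad\text{on }\{y\geq0\}
\]
defines a complete, properly embedded, simply-connected minimal surface $\mathcal E_b$ whose boundary is a straight line. The surface $\mathcal E_0$ is half of Enneper's surface. For $b\neq0$, the surface $\mathcal E_b$ is unstable.
\end{proposition}

\begin{proof}
The data defines an immersion with $ds\geq|z||dz|$, so it is complete. Its height function is $x_3=xy$. The level $x_3=0$ consists of the real axis and the positive imaginary axis. Along these, \eqref{weier} gives respectively
\[
d(x_1+ix_2)=\tfrac i2\big(e^{-bx^2}+x^2e^{bx^2}\big)dx,\qquad
d(x_1+ix_2)=\tfrac12\big(e^{by^2}+y^2e^{-by^2}\big)dy .
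\]
So the real axis maps onto a line, and the imaginary half-axis maps onto a ray perpendicular to it. This level is embedded.

Every other level $\{xy=c\}$ is a single curve. By \eqref{weier}, its image has tangent direction $\pm ie^{i\arg g}$, and $\arg g=\arg z+2bc$ ranges over an interval of length $\pi/2$. The image is therefore a graph over a line, with slope at most one. This proves that $\mathcal E_b$ is embedded.

On each level, the distance in $\rth$ from the point where $|x|=y$ is at least $|x^2-y^2|/(2\sqrt2)$. Hence $\mathcal E_b$ is proper.

For $b=0$ the data is Enneper's. For $b\neq0$ the total curvature is infinite, while the normal turns through only a finite total angle along the boundary. No surface in Theorem~\ref{th3} has both properties, so $\mathcal E_b$ is not stable.
\end{proof}

\end{document}
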